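\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Ancient and Immortal Ricci Flows from Orbifold Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth ancient Ricci flows which emerge from spherical orbifolds, and smooth immortal Ricci flows which converge to hyperbolic orbifolds. The dimension is arbitrary. At each singular point one may prescribe any linearly stable Ricci-flat ALE bubble whose infinitesimal deformations are unobstructed to second order, for instance any Calabi--Yau ALE manifold. This proves a conjecture of Deruelle--Ozuch on flows bubbling off Calabi metrics in dimensions at least six. It also proves their conjecture on general stable bubbles under the second order condition. The main tool is the scale invariant weighted eigenvalue problem which Yudowitz used to study the Morse index of Ricci shrinkers. We use it to obtain a spectral gap that is uniform as the bubbles collapse.
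\end{abstract}

\tableofcontents

\section{Introduction}\label{introduction}

This article concerns Ricci flows on closed manifolds whose limit at time $-\infty$ or $+\infty$ is a singular space. We fix $n\geq4$ and $\kappa\in\{1,-1\}$, set $\Lambda:=(n-1)\kappa$, and work with the normalized flow
\begin{equation}\label{nrf}
\partial_t g=-2\Ric(g)+2\Lambda g.
\end{equation}
Its fixed points are the Einstein metrics with constant $\Lambda$. If $g(t)$ solves \eqref{nrf}, then $e^{-2\Lambda t}g(t)$ solves the usual Ricci flow in the time variable $s=-e^{-2\Lambda t}/2\Lambda$. Thus a limit as $t\to-\infty$ with $\kappa=1$ is the blow-down of an ancient flow. A limit as $t\to\infty$ with $\kappa=-1$ describes the long time behavior of an immortal flow.

Bamler's structure theory \cite{bamler} allows such limits to be singular, and one would like to know which singular spaces occur. For sequences of Einstein metrics, orbifold points form by the bubbling off of Ricci-flat asymptotically locally Euclidean (ALE) spaces \cite{anderson,bkn}. Reversing this process is obstructed in general, as shown by Biquard \cite{biquard}, Morteza--Viaclovsky \cite{mv} and Ozuch \cite{ozuch2,ozuch4}; see also the recent work of Yao \cite{yao} in general dimensions. Brendle--Kapouleas \cite{bk} found that an obstruction of this kind can drive an ancient Ricci flow out of a flat orbifold. The result closest to ours is the following part of Theorems 1.3 and 1.4 in \cite{do}.

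\begin{theorem}[Deruelle--Ozuch]\label{do_thm}
Let $X$ be a closed Einstein $4$-orbifold with isolated singularities whose groups lie in $\mathrm{SU}(2)$. Let $M$ be obtained by gluing hyperk\"ahler ALE manifolds to its singular points. If $X=S^4/\Gamma$, then $M$ carries ancient normalized Ricci flows converging to $X$ as $t\to-\infty$. If the self-dual block of the curvature of $X$ is negative definite, then $M$ carries immortal normalized Ricci flows converging to $X$ as $t\to\infty$.
\end{theorem}

Ancient K\"ahler--Ricci flows from certain four-dimensional K\"ahler orbifold solitons have since been obtained by Naff--Ozuch \cite{no}. The proof of Theorem \ref{do_thm} depends on the four-dimensional formalism and on the hyperk\"ahler structure of the bubbles. In Section 1.4 of \cite{do} the following two conjectures are made.

\begin{itemize}
\item[(A)] In each dimension $2m\geq6$ there is an ancient flow coming from $S^{2m}/\mathbb{Z}_m$, and hyperbolic orbifolds with $\mathbb{C}^m/\mathbb{Z}_m$ singularities are limits of immortal flows. In both cases the bubbles are Calabi's metric \cite{calabi}.
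\item[(B)] For spherical and hyperbolic $4$-orbifolds, the hyperk\"ahler bubbles can be replaced by any stable Ricci-flat ALE manifolds.
\end{itemize}

General Calabi--Yau bubbles are singled out there as a harder problem than (A). As far as we know, all of these questions have remained open. To state our result we need two conditions on a bubble. They involve the Lichnerowicz Laplacian $L_bk:=\Delta k+2\Rm_b\ast k$ of a Ricci-flat metric $b$, acting on symmetric $2$-tensors.

\begin{definition}\label{stable_defn}
Let $(N,b)$ be a Ricci-flat ALE manifold and let $\cK$ be the $L^2$-kernel of $L_b$. We call $(N,b)$ \emph{linearly stable} if
\begin{equation*}
\cB_b[k]:=\int_N|\nabla k|^2-2\langle\Rm_b\ast k,k\rangle\,dV_b\geq0
\end{equation*}
for all compactly supported $k$. We call it \emph{unobstructed to second order} if, for all $o,o'\in\cK$,
\begin{equation}\label{unobstructed}
\int_N\Big\langle\frac{d^2}{ds^2}\Big|_{s=0}\Ric(b+so),\,o'\Big\rangle\,dV_b=0.
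\end{equation}
\end{definition}

Condition \eqref{unobstructed} is the vanishing of Koiso's obstruction \cite{koiso}. It follows from integrability, which is the usual hypothesis in the stability theory of these spaces \cite{dk,sw}. Our main theorem is the following.

\begin{theorem}\label{main_thm}
Let $(X,g_o)$ be a closed $n$-orbifold of constant curvature $\kappa=\pm1$, $n\geq4$, whose singular set consists of points $p_1,\dots,p_\ell$, $\ell\geq1$, modeled on $\R^n/\Gamma_j$. For each $j$, let $(N_j,b_j)$ be a Ricci-flat ALE manifold asymptotic to $\R^n/\Gamma_j$ which is linearly stable and unobstructed to second order. Let $M$ be the closed manifold obtained by gluing each $N_j$ to $X$ at $p_j$, and set
\begin{equation*}
\eps(t):=e^{at},\qquad a:=\frac{(n-2)\kappa}{2}.
\end{equation*}
Then \eqref{nrf} has a smooth solution $g(t)$ on $M$, defined on some $(-\infty,T]$ if $\kappa=1$ and on some $[T,\infty)$ if $\kappa=-1$, with the following properties as $\kappa t\to-\infty$.
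\begin{enumerate}
\item $(M,g(t))\to(X,g_o)$ in the Gromov--Hausdorff sense, and in the smooth Cheeger--Gromov sense away from the $p_j$.
\item For each $j$ and suitable base points, $(M,\eps(t)^{-2}g(t))\to(N_j,b_j)$ in the smooth pointed Cheeger--Gromov sense.
\item There is a $C>0$ such that $C^{-1}\eps(t)^{-2}\leq\max_M|\Rm_{g(t)}|\leq C\eps(t)^{-2}$, and every ball of radius $r\leq1$ has volume at least $C^{-1}r^n$.
\end{enumerate}
\end{theorem}

For the unnormalized flow the maximal curvature is comparable to $|s|^{-n/(2n-2)}$, so these flows are non-collapsed and of Type II. When $n=4$ this is the rate $|s|^{-2/3}$ found in \cite{do}. No symmetry or special holonomy is assumed, and the bubbles and their relative sizes can be chosen independently at the different singular points.

\begin{corollary}\label{cy_cor}
The conclusions of Theorem \ref{main_thm} hold whenever the $N_j$ are Calabi--Yau ALE manifolds. In particular, for every $m\geq3$ they hold with Calabi bubbles for $S^{2m}/\mathbb{Z}_m$ and for every closed hyperbolic orbifold whose singularities are of type $\mathbb{C}^m/\mathbb{Z}_m$. Such hyperbolic orbifolds exist for every odd prime $m$.
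\end{corollary}

This proves (A), and it covers Joyce's metrics on crepant resolutions \cite{joyce} as well. Theorem \ref{main_thm} also proves (B), in every dimension, for bubbles satisfying \eqref{unobstructed}. We do not prove (B) for a stable bubble which violates \eqref{unobstructed}; we know of no such bubble. We also do not treat the orbifolds of non-constant curvature allowed in Theorem \ref{do_thm}.

Our strategy comes from Yudowitz's proof \cite{yudowitz} that index plus nullity is upper semi-continuous along bubbling sequences of Ricci shrinkers. That proof builds on work of Da Lio--Gianocca--Rivi\`ere \cite{dlgr} and Workman \cite{workman}. The idea is to weight the eigenvalue problem by $\rho^{-2}$, where $\rho$ is the distance to the bubbles, cut off at their scale. The problem then survives a blow-up, the necks contribute nothing, and the weighted kernel on a bubble is its $L^2$-kernel. We run this argument on an approximate solution of \eqref{nrf}. It shows that, off finitely many explicit modes, the stability operator controls the \emph{weighted} norm uniformly in time. In that norm the kernel of the bubbles is only weakly coupled to everything else, both linearly and nonlinearly. An $L^2$ energy estimate and a finite dimensional ODE then suffice to correct the approximate solution.

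The approximate solution is a conformal change of the bubble by a function $u$ with $\Delta u=2n$. The role of this function and its Hessian for space forms was found by Biquard--Hein \cite{bh} and Ozuch \cite{ozu2_dummy,ozuch4}. Passing from an approximate solution to a true one through a spectral estimate is familiar from sharp interface limits, see \cite{abc}.

The paper is organized as follows. Section \ref{preliminaries} collects facts about the bubbles and the Ricci--DeTurck flow, and Section \ref{approximate} constructs the approximate solution. The weighted eigenvalue problem is studied in Section \ref{weighted}. Section \ref{proofs} contains the linear and nonlinear estimates and the proofs of Theorem \ref{main_thm} and Corollary \ref{cy_cor}.

\section{Preliminaries}\label{preliminaries}

\subsection{The Bubbles}

By a Ricci-flat ALE manifold asymptotic to $\R^n/\Gamma$ we mean a complete connected Ricci-flat manifold $(N,b)$ which, outside a compact set, has coordinates $y\in\{|y|>R_0\}/\Gamma$ with $\partial^i(b-e)=O(|y|^{-n-i})$ for all $i\geq0$. Here $e$ is the Euclidean metric and $\Gamma\subset\mathrm{O}(n)$ acts freely on $S^{n-1}$. Requiring order $n$ is no restriction, by \cite{bkn,ks}. Fix a smooth function $r\geq1$ on $N$ which, after enlarging $R_0$, equals $|y|$ on $\{|y|>R_0\}$ and is at most $R_0$ elsewhere. For a tensor on $N$, the notation $O(r^\sigma)$ includes the bounds $O(r^{\sigma-i})$ on all its $i$-th derivatives.

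\begin{lemma}\label{u_lemma}
There is a function $u$ on $N$ with $\Delta u=2n$ such that, for every $\tau<n$,
\begin{equation*}
u-r^2=O(r^{2-\tau}),\qquad S:=\nabla^2u-2b=O(r^{-\tau}),\qquad P:=|\nabla u|^2-4u=O(r^{2-\tau}).
\end{equation*}
Moreover, every compactly supported Lipschitz function $\varphi$ satisfies
\begin{equation}\label{hardy}
\int_Nr^{-2}\varphi^2\,dV_b\leq C\int_N|\nabla\varphi|^2\,dV_b.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Delta r^2-2n=O(r^{-n})$. For $2<\tau<n$, the Laplacian is an isomorphism from functions of order $r^{2-\tau}$ to functions of order $r^{-\tau}$ in weighted H\"older spaces (see \cite{bartnik,joyce}). This gives $u$, which does not depend on $\tau$ by the maximum principle. The bounds on $S$ and $P$ follow.

Since $P$ is bounded, we can add a constant to $u$ to get $v\geq1$ with $|\nabla u|^2\leq4v$. Then $v$ is comparable to $r^2$ and $\mathrm{div}(v^{-1}\nabla u)\geq(2n-4)v^{-1}$. Multiplying by $\varphi^2$ and integrating gives
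\begin{equation*}
(2n-4)\int v^{-1}\varphi^2\leq4\int v^{-1/2}|\varphi||\nabla\varphi|,
\end{equation*}
and \eqref{hardy} follows from the Cauchy--Schwarz inequality.
\end{proof}

Let $\mathcal{H}$ be the space of symmetric $2$-tensors $k$ with $\nabla k\in L^2$ and $r^{-1}k\in L^2$. Cutting off at large $r$ shows that compactly supported tensors are dense in $\mathcal{H}$. The next lemma is known (compare \cite{dk} and Section 4 of \cite{yudowitz}), and we include a proof of the form we need.

\begin{lemma}\label{kernel_lemma}
The kernel of $L_b$ in $\mathcal{H}$ equals $\cK$ and is finite dimensional. Its elements are trace-free, divergence-free, and $O(r^{-\tau})$ for every $\tau<n$.
\end{lemma}

\begin{proof}
Since the curvature is bounded, $\cK\subset\mathcal{H}$. Let $k\in\mathcal{H}$ satisfy $L_bk=0$. Elliptic estimates at scale $r$ give $k=O(r^{1-n/2})$. As $b$ is Ricci-flat, $\Delta\,\mathrm{tr}\,k=0$ and $\Delta\,\mathrm{div}\,k=0$, so both vanish by the maximum principle. In the coordinates at infinity $\Delta_ek=O(r^{-n-2})$. Expanding the Newtonian potential gives
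\begin{equation*}
k_{ij}=A_{ij}|y|^{2-n}+A_{ijl}\,y^l|y|^{-n}+O(r^{-\tau})
\end{equation*}
with constant coefficients which are symmetric in $i,j$. The leading term of $\mathrm{div}\,k=0$ forces $A_{ij}=0$. The next term gives $A_{ijl}+A_{lji}=\delta_{il}v_j$ for some vector $v$, hence
\begin{equation*}
2A_{ijl}=\delta_{il}v_j+\delta_{jl}v_i-\delta_{ij}v_l.
\end{equation*}
Now $\mathrm{tr}\,k=0$ gives $(2-n)v=0$. So $k=O(r^{-\tau})$, and in particular $k\in L^2$.

Finally, $\int|\nabla k|^2\leq C\int r^{-n-2}|k|^2$ on the kernel. By \eqref{hardy} and Rellich's theorem, its unit ball in $\mathcal{H}$ is compact.
\end{proof}

\subsection{The Ricci--DeTurck Operator}

Given metrics $\bar g$ and $g=\bar g+h$, let $W^l:=g^{ij}(\Gamma(g)^l_{ij}-\Gamma(\bar g)^l_{ij})$. The standard computation \cite{shi} gives
\begin{equation}\label{deturck}
-2\Ric(g)+\mathcal{L}_Wg=-2\Ric(\bar g)+\Delta_Lh+Q(h).
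\end{equation}
Here $\Delta_Lh=\Delta h+2\Rm\ast h-\Ric\circ h-h\circ\Ric$ is taken with respect to $\bar g$, and
\begin{equation}\label{q_structure}
Q(h)=h\ast\nabla^2h+\nabla h\ast\nabla h+\Rm\ast h\ast h,
\end{equation}
with coefficients which are universal smooth functions of $h$ for $|h|\leq\frac12$. We write $Q(h)=Q_2(h,h)+Q_3(h)$, where $Q_2$ is symmetric and bilinear and $Q_3$ vanishes to third order. The part of $W$ which is linear in $h$ is $W_1(h)=\mathrm{div}\,h-\frac12\nabla\mathrm{tr}\,h$.

\begin{lemma}\label{cubic_lemma}
If $(N,b)$ is unobstructed to second order, then $\int_N\langle Q_2(o,o'),o''\rangle\,dV_b=0$ for all $o,o',o''\in\cK$, where $Q_2$ is taken with respect to $b$.
\end{lemma}

\begin{proof}
By Lemma \ref{kernel_lemma}, $W_1(o)=0$. So the second order part of \eqref{deturck} reads
\begin{equation*}
Q_2(o,o)=-\frac{d^2}{ds^2}\Big|_{s=0}\Ric(b+so)+\mathcal{L}_{W_2}b,\qquad W_2=o\ast\nabla o.
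\end{equation*}
The last term is orthogonal to the divergence-free tensor $o''$. Now use \eqref{unobstructed} and polarize.
\end{proof}

\section{The Approximate Solution}\label{approximate}

From now on we are in the setting of Theorem \ref{main_thm}. We drop the index $j$ when we work near one singular point. The time interval is $I:=\{t:\eps(t)\leq\eps_0\}$, where $\eps_0$ will be taken small, and $T$ is its finite endpoint. Constants denoted by $C$ or $c$ do not depend on $t$ or $\eps_0$.

\subsection{The Gluing}

Choose $r_0>0$ small, so that the singular points have disjoint neighborhoods $\{|x|<3r_0\}/\Gamma$ on which
\begin{equation*}
g_o=\big(1+\tfrac{\kappa}{4}|x|^2\big)^{-2}e.
\end{equation*}
For $t\in I$, let $M_t$ be obtained from $X\setminus\bigcup_j\{|x|\leq\eps R_0\}$ and the sets $\{\eps r<3r_0\}\subset N_j$ by identifying $x=\eps y$. Set $\rho:=\eps r$ on the latter sets. Thus $\rho=|x|$ on the overlaps, and we extend $\rho$ to the rest of $X$ as a fixed smooth function which is at least $3r_0$. Note that $\eps\leq\rho\leq C$.

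Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. With $u$ from Lemma \ref{u_lemma}, define
\begin{equation}\label{ansatz}
\Omega:=1+\tfrac{\kappa}{4}\eps^2u,\qquad \bar g(t):=\chi(\rho/r_0)\,\Omega^{-2}\eps^2b+\big(1-\chi(\rho/r_0)\big)g_o.
\end{equation}

The $M_t$ are the fibers of a bundle over $I$. We trivialize it by the flow of the vector field
\begin{equation*}
\mathbf{T}:=\chi(\rho/r_0)\Big(\partial_t|_y-\frac a2\nabla^bu\Big)+\big(1-\chi(\rho/r_0)\big)\partial_t|_x,
\end{equation*}
where $\partial_t|_y$ fixes the points of $N$ and $\partial_t|_x$ fixes the points of $X$. On the overlap we have $\partial_t|_x=\partial_t|_y-a\,y^i\partial_{y^i}$. In this way $\bar g(t)$ becomes a family of metrics on the fixed manifold $M$, and $\partial_t$ will denote the Lie derivative along $\mathbf{T}$.

Norms and covariant derivatives on $M$ are taken with respect to $\bar g(t)$. For a time dependent tensor we write $F=O_*(f)$ if $\rho^i|\nabla^i\partial_t^lF|\leq C_{i,l}f$ for all $i,l\geq0$. We will often use that $\int_M\rho^{-p}\,dV$ is at most $C$ for $p<n$, at most $C|\log\eps|$ for $p=n$, and at most $C\eps^{n-p}$ for $p>n$.

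\subsection{The Error}

\begin{lemma}\label{error_lemma}
Let $2<\tau<n$. Then the following hold.
\begin{enumerate}
\item $\partial_t\bar g=O_*(1)$, $\rho=O_*(\rho)$ and $\rho^2\Rm=O_*(\rho^2+(\eps/\rho)^\tau)$. The injectivity radius at each point is at least $c\rho$.
\item On $\{\rho>\eps R_0\}$ we have $\bar g-g_o=O_*((\eps/\rho)^\tau)$ and $\mathbf{T}-\partial_t|_x=O_*(\rho(\eps/\rho)^\tau)$.
\item The error $E:=-2\Ric(\bar g)+2\Lambda\bar g-\partial_t\bar g$ satisfies $E=O_*(\rho^2(\eps/\rho)^\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\partial_t\eps=a\eps$ and $\nabla^bu=O(r)$, applying $\partial_t$ preserves the order of any tensor on $N$ multiplied by a power of $\eps$. Part 2 now follows from $b-e=O(r^{-n})$ and $u-r^2=O(r^{2-\tau})$. It implies parts 1 and 3 on $\{\rho\geq r_0\}$, because $g_o$ is a fixed point of \eqref{nrf}.

On $\{\rho\leq r_0\}$, put $\gamma:=\eps^2b$, $U:=\eps^2u$, $\hat S:=\eps^2S$ and $\hat P:=\eps^2P$, so that $\bar g=\Omega^{-2}\gamma$. With respect to $\gamma$ we have
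\begin{equation*}
\nabla^2U=2\gamma+\hat S,\qquad\Delta U=2n,\qquad|\nabla U|^2=4U+\hat P,
\end{equation*}
and $\hat S=O_*((\eps/\rho)^\tau)$, $\hat P=O_*(\rho^2(\eps/\rho)^\tau)$. The choice of $\mathbf{T}$ gives
\begin{equation*}
\partial_t\gamma=2a\gamma-a\nabla^2U=-a\hat S,\qquad\partial_tU=2aU-\frac a2|\nabla U|^2=-\frac a2\hat P,
\end{equation*}
and therefore
\begin{equation}\label{dt_gbar}
\partial_t\bar g=-a\Omega^{-2}\hat S+\frac{a\kappa}{4\Omega}\hat P\,\bar g.
\end{equation}
The function $\Omega$ is bounded above and below and has bounded gradient and Hessian. Together with \eqref{dt_gbar} and $\Rm_b=O(r^{-n-2})$, this gives part 1.

Next, $\gamma$ is Ricci-flat and $|\nabla\Omega|^2=\kappa(\Omega-1)+\hat P/16$. The formula for a conformal change gives
\begin{align*}
\Ric(\bar g)&=(n-2)\frac{\nabla^2\Omega}{\Omega}+\Big(\frac{\Delta\Omega}{\Omega}-(n-1)\frac{|\nabla\Omega|^2}{\Omega^2}\Big)\gamma\\
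&=\frac{a}{2\Omega}\hat S+(n-1)\Big(\kappa-\frac{\hat P}{16}\Big)\bar g,
\end{align*}
where we used $a=(n-2)\kappa/2$. Combining this with \eqref{dt_gbar} yields
\begin{equation*}
E=-a\frac{\Omega-1}{\Omega^2}\hat S+\frac18\Big(n-1-\frac{n-2}{\Omega}\Big)\hat P\,\bar g.
\end{equation*}
Since $\Omega-1=O_*(\rho^2)$, part 3 follows.
\end{proof}

Without the term $\partial_t\bar g$, the error would contain $-a\Omega^{-1}\hat S$, which has size one on the bubble. The rate $a$ is chosen so that the change of scale cancels it.

\section{The Weighted Eigenvalue Problem}\label{weighted}

Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(M,\bar g(t))$, and set
\begin{equation*}
\|k\|_\rho^2:=\|\nabla k\|^2+\|\rho^{-1}k\|^2.
\end{equation*}
The stability operator of $\bar g(t)$ is $\cA:=\Delta_L+2\Lambda$. It is self-adjoint, and we set $\cB[k]:=-(\cA k,k)$. On $(X,g_o)$ the corresponding operator is $L_{g_o}=\Delta+2\Rm\ast$, which has discrete spectrum. Throughout this section $n-\frac14<\tau<n$.

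\subsection{The Approximate Eigenmodes}

Since $\partial_t\bar g$ is bounded, there is a constant $C_0$ such that
\begin{equation}\label{c0}
\Big|\frac{d}{dt}(k,k')-(\partial_tk,k')-(k,\partial_tk')\Big|\leq2C_0\int_M|k||k'|\,dV.
\end{equation}
Fix
\begin{equation*}
\mu:=C_0+|a|\Big(\frac n2+2\Big)+1.
\end{equation*}
We use two kinds of modes.
\begin{itemize}
\item \emph{Bubble modes.} For each $j$ and each $o$ in a fixed $L^2$-orthonormal basis of $\cK_j$, set $Z:=\chi(2\rho/r_0)\,\eps^{2-n/2}o$.
\item \emph{Body modes.} Fix an orthonormal basis of eigentensors on $X$, with $L_{g_o}\phi+\lambda\phi=0$. For each $\phi$ with $\lambda\leq\mu$, set $Y:=(1-\chi(\rho/\sqrt\eps))\phi$.
\end{itemize}
We list all of these finitely many tensors as $Y_\nu(t)$, and keep the letter $Z$ for bubble modes. Body modes are $O_*(1)$. By Lemma \ref{kernel_lemma} and $2\tau>n+2$, bubble modes satisfy
\begin{equation}\label{z_bounds}
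Z=O_*\big(\eps^{-n/2}(\eps/\rho)^\tau\big),\qquad\|\rho Z\|\leq C\eps,\qquad\|Z\|_\rho\leq C\eps^{-1}.
\end{equation}

\begin{lemma}\label{modes_lemma}
There is a constant matrix $B$ such that, with
\begin{equation*}
R_\nu:=(\cA-\partial_t)Y_\nu-\sum_{\nu'}B_{\nu'\nu}Y_{\nu'},
\end{equation*}
the following hold as $\eps\to0$.
\begin{enumerate}
\item The Gram matrix $(Y_\nu,Y_{\nu'})$ tends to the identity, and $\|Y\|_\rho\leq C$ for body modes.
\item $\|\rho\cA Y_\nu\|+\|\rho\,\partial_tY_\nu\|\leq C$.
\item $\|\rho R_\nu\|\to0$ and $(R_\nu,Y_{\nu'})\to0$ for all $\nu,\nu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $\|Y\|_\rho$ holds because $Y=O_*(1)$ and $n>2$. It gives $|(Z,Y)|\leq\|\rho Z\|\|\rho^{-1}Y\|\leq C\eps$. The other entries of the Gram matrix converge by dominated convergence. This proves part 1.

Consider a bubble mode $Z$. On its support $\bar g=\eps^2b_\eps$, where
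\begin{equation}\label{b_eps}
b_\eps:=\big(1+\tfrac\kappa4\eps^2u\big)^{-2}b=b+\eps^2O(r^2).
\end{equation}
Thus $\cA=\eps^{-2}\Delta_{L,b_\eps}+2\Lambda$. Since $\Delta_{L,b}\,o=0$, the tensor $\eps^{-2}\Delta_{L,b_\eps}o$ is bounded by $Cr^{-\tau}$. It converges pointwise as $\eps\to0$, because $b_\eps$ depends smoothly on $\eps^2$. Also
\begin{equation*}
\partial_t\big(\eps^{2-n/2}o\big)=\eps^{2-n/2}\Big(\big(2-\tfrac n2\big)a\,o-\tfrac a2\mathcal{L}_{\nabla u}o\Big).
\end{equation*}
The derivatives of the cut-off live where $\eps r$ is comparable to $1$, so they obey the same bound. Hence each of $\cA Z$ and $\partial_tZ$ has the form $\eps^{2-n/2}\psi_\eps$, where $|\psi_\eps|_b\leq Cr^{-\tau}$ and $\psi_\eps$ converges pointwise on $N$.

It follows that $\|\rho\cA Z\|+\|\rho\,\partial_tZ\|\leq C\eps$. By dominated convergence, $((\cA-\partial_t)Z,Z')$ has a limit for each bubble mode $Z'$. We take these limits as the entries in the column of $B$ belonging to $Z$, and set the remaining entries of that column to zero. Then $\|\rho R_\nu\|\leq C\eps$ and $(R_\nu,Z')\to0$. For a body mode $Y$ we have $|(R_\nu,Y)|\leq\|\rho R_\nu\|\|\rho^{-1}Y\|\to0$.

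Now let $Y_\nu$ be a body mode with eigenvalue $\lambda$. Put $B_{\nu\nu}:=-\lambda$ and set the rest of its column to zero. Then $R_\nu$ is supported in $\{\rho\geq\sqrt\eps\}$. The cut-off contributes at most $C\rho^{-2}$ on $\{\rho\leq2\sqrt\eps\}$. By part 2 of Lemma \ref{error_lemma}, all other terms are at most $C\rho^{-2}(\eps/\rho)^\tau$. Thus
\begin{equation*}
|R_\nu|\leq C\rho^{-2}(\sqrt\eps/\rho)^\tau,\qquad\|\rho R_\nu\|^2\leq C\eps^{(n-2)/2}.
\end{equation*}
Together with $\partial_tY_\nu=O_*(1)$, this gives part 2. Finally, $\int_{\{\rho\geq\sqrt\eps\}}\rho^{-2}|Y_{\nu'}|^2\,dV$ is bounded for every mode; for a bubble mode it is at most $C\eps^{\tau-n/2-1}$. So $(R_\nu,Y_{\nu'})\to0$.
\end{proof}

\subsection{The Uniform Spectral Gap}

We now bound from below the first eigenvalue of $\cB[k]-\mu\|k\|^2$ relative to the weighted norm $\|\rho^{-1}k\|^2$, on the orthogonal complement of the modes. The proof follows the body, bubble and neck analysis of \cite{yudowitz}, with \eqref{hardy} in place of the Lorentz--Sobolev inequality.

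\begin{proposition}\label{gap}
There is a $c>0$ such that, if $\eps_0$ is small, $t\in I$, and $k\in W^{1,2}(M)$ satisfies $(k,Y_\nu(t))=0$ for all $\nu$, then
\begin{equation*}
\cB[k]\geq\mu\|k\|^2+c\|k\|_\rho^2.
\end{equation*}
\end{proposition}

\begin{proof}
We can write $\cB[k]-\mu\|k\|^2=\|\nabla k\|^2-(Vk,k)$, where by Lemma \ref{error_lemma}
\begin{equation}\label{potential}
\rho^2|V|\leq C\big(\rho^2+(\eps/\rho)^\tau\big)\leq C.
\end{equation}
So it is enough to bound this expression from below by $c\|\rho^{-1}k\|^2$. If that fails, there are $\eps_i\to0$ and tensors $k_i$, orthogonal to the modes, with
\begin{equation}\label{contra}
\|\rho^{-1}k_i\|=1,\qquad\limsup_{i\to\infty}\big(\|\nabla k_i\|^2-(Vk_i,k_i)\big)\leq0.
\end{equation}
By \eqref{potential}, $\|\nabla k_i\|$ is bounded. We pass to subsequences freely.

\emph{The body region.} Away from the singular points, $k_i\to k_\infty$ weakly in $W^{1,2}_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$. Both $\nabla k_\infty$ and $\rho^{-1}k_\infty$ lie in $L^2$, so a cut-off argument shows that $k_\infty\in W^{1,2}(X)$. Since $\int_{\{\rho\leq s\}}|k_i|^2\leq s^2$, we have $\|k_i\|\to\|k_\infty\|_{L^2(X)}$. For the same reason, $k_\infty$ is orthogonal to all eigentensors with $\lambda\leq\mu$. Hence
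\begin{equation*}
D_0:=\int_X|\nabla k_\infty|^2-2\langle\Rm\ast k_\infty,k_\infty\rangle-\mu|k_\infty|^2\,dV_{g_o}\geq0,
\end{equation*}
with equality only if $k_\infty=0$.

\emph{The bubble regions.} Replacing $\bar g$, $\rho$ and $k_i$ by $\eps_i^{-2}\bar g$, $r$ and $\tilde k_i:=\eps_i^{n/2-3}k_i$ preserves both terms of $\|k_i\|_\rho$. So $\tilde k_i\to k^j\in\mathcal{H}$ on $N_j$, weakly in $W^{1,2}_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$. For $o\in\cK_j$ we have $ro\in L^2$, while $r^{-1}\tilde k_i$ is bounded in $L^2$. Therefore the relation $\eps_i^{-1}(k_i,Z)=0$ passes to the limit and gives $\int\langle k^j,o\rangle=0$.

By linear stability and density, $\cB_{b_j}\geq0$ on $\mathcal{H}$. Thus $D_j:=\cB_{b_j}[k^j]\geq0$, and equality implies $L_{b_j}k^j=0$. In that case $k^j\in\cK_j$ by Lemma \ref{kernel_lemma}, so $k^j=0$.

\emph{The neck regions.} By \eqref{potential} and \eqref{contra}, for large $R$,
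\begin{equation*}
\int_{\{R\eps_i\leq\rho\leq1/R\}}|V||k_i|^2\,dV\leq C(R^{-2}+R^{-\tau}).
\end{equation*}
On $\{\rho\geq1/R\}$ we have $V\to2\Rm_{g_o}\ast{}+\mu$, and on $\{r\leq R\}\subset N_j$ we have $\eps_i^2V\to2\Rm_{b_j}\ast$. Letting $i\to\infty$ and then $R\to\infty$, we see that $(Vk_i,k_i)$ converges to the sum of the zeroth order terms of the body and the bubbles.

The gradient term is lower semi-continuous, so \eqref{contra} gives $D_0+\sum_jD_j\leq0$. Hence $k_\infty$ and all $k^j$ vanish. Then $\|k_i\|\to0$ and $(Vk_i,k_i)\to0$, so $\|\nabla k_i\|\to0$ by \eqref{contra}. Applying \eqref{hardy} to $\chi(2\rho/r_0)|k_i|$ on each $N_j$ gives
\begin{equation*}
1=\|\rho^{-1}k_i\|^2\leq C\big(\|\nabla k_i\|^2+\|k_i\|^2\big)\to0,
\end{equation*}
which is a contradiction.
\end{proof}

\section{Proof of the Main Results}\label{proofs}

By \eqref{deturck}, the metric $g=\bar g+h$ solves $\partial_tg=-2\Ric(g)+2\Lambda g+\mathcal{L}_Wg$ exactly when
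\begin{equation}\label{h_eqn}
\partial_th-\cA h=E+Q(h).
\end{equation}
We solve this equation by a contraction argument.

\subsection{Function Spaces}

The matrix $B$ does not depend on $\tau$. Choose $\eta\in(0,\frac12)$ so that $\beta:=a(\frac n2+2-\eta)$ is not the real part of an eigenvalue of $B$, and set
\begin{equation*}
\tau:=n-\frac\eta2,\qquad\delta(t):=\eps(t)^{\frac n2+2-\eta}=e^{\beta t}.
\end{equation*}
Below, $J$ ranges over the intervals of length one in $I$, and $\delta_J:=\max_J\delta$.

Fix $\alpha\in(0,1)$ and a small $c_0>0$. For $(x,t)\in M\times I$ and $\rho=\rho(x,t)$, consider the cylinder $B_{\bar g(t)}(x,c_0\rho)\times((t-c_0\rho^2,t]\cap I)$. Let $|h|_{i,\alpha}(x,t)$ be the parabolic $C^{i,\alpha}$-norm of $\rho^{-2}h$ on it, taken with respect to the metric $\rho^{-2}\bar g$ and the time $\rho^{-2}t$. Thus $|h|_{0,\alpha}$ controls $|h|$, and $|h|_{2,\alpha}$ controls $|h|+\rho|\nabla h|+\rho^2|\nabla^2h|$. By Lemma \ref{error_lemma}, the rescaled cylinders have uniformly bounded geometry, and $\rho$ and $\delta$ vary on them by bounded factors.

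Let $\Pi=\Pi(t)$ be the $L^2$-orthogonal projection onto the span of the bubble modes. By \eqref{z_bounds},
\begin{equation}\label{pi_bound}
\|\Pi w\|_\rho\leq C\|w\|_\rho.
\end{equation}
Let $\cX$ and $\cY$ be the Banach spaces of time dependent symmetric $2$-tensors defined by the norms
\begin{align*}
\|h\|_\cX&:=\sup_{M\times I}\frac{\rho^{n/2}|h|_{2,\alpha}}{\delta}+\sup_I\frac{\|h\|}{\delta}+\sup_J\frac1{\delta_J}\Big(\int_J\|h-\Pi h\|_\rho^2\,dt\Big)^{1/2},\\
\|F\|_\cY&:=\sup_{M\times I}\frac{\rho^{n/2+2}|F|_{0,\alpha}}{\delta}+\sup_I\frac{\|\rho F\|}{\delta}+\sup_J\frac1{\delta_J}\int_J\sum_Z|(F,Z)|\,dt.
\end{align*}

\begin{lemma}\label{e_norm}
We have $\|E\|_\cY\leq C\eps_0^{\eta/4}$.
\end{lemma}

\begin{proof}
Since $n\geq4$, we have $\eps^\tau\leq\delta\eps^{\eta/2}$. By Lemma \ref{error_lemma} and \eqref{z_bounds},
\begin{align*}
\rho^{n/2+2}|E|_{0,\alpha}&\leq C\eps^\tau\rho^{n/2+4-\tau}\leq C\big(\eps^\tau+\eps^{n/2+4}\big),\\
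\|\rho E\|&\leq C\big(\eps^\tau+\eps^{n/2+3}\big)|\log\eps|^{1/2},\\
|(E,Z)|&\leq C\eps^{2\tau-n/2}\int_M\rho^{2-2\tau}\,dV\leq C\eps^{n/2+2}.
\end{align*}
Each of these is at most $C\delta\eps^{\eta/4}$.
\end{proof}

\subsection{The Linear Problem}

\begin{proposition}\label{linear}
If $\eps_0$ is small, there is a linear map $\mathcal{S}:\cY\to\cX$ with $(\partial_t-\cA)\mathcal{S}F=F$ and $\|\mathcal{S}F\|_\cX\leq C\|F\|_\cY$.
\end{proposition}

\begin{proof}
\emph{Step 1: the complement of the modes.} Let $G$ be continuous with $\|\rho G(t)\|\leq A\delta(t)$. We solve
\begin{equation}\label{k_eqn}
\partial_tk=\cA k+G+\sum_\nu c_\nu(t)Y_\nu,\qquad(k,Y_\nu)=0\text{ for all }\nu.
\end{equation}
Define $\hat Y_\nu$ by $\frac d{dt}(k,Y_\nu)=(\partial_tk,Y_\nu)+(k,\hat Y_\nu)$. By \eqref{c0}, $|\hat Y_\nu|\leq|\partial_tY_\nu|+2C_0|Y_\nu|$. The constraints in \eqref{k_eqn} are preserved in time if we define $c=(c_\nu)$ by
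\begin{equation}\label{c_defn}
\sum_\nu c_\nu(Y_\nu,Y_{\nu'})=-(G,Y_{\nu'})-(k,\cA Y_{\nu'}+\hat Y_{\nu'}).
\end{equation}
With this definition, the first equation in \eqref{k_eqn} is a linear parabolic system plus a finite rank operator which is bounded on $L^2$. So for each $t_0\in I$ it has a unique solution on $I\cap[t_0,\infty)$ with $k(t_0)=0$.

Pair the equation with $k$. Using \eqref{c0}, Proposition \ref{gap}, the choice of $\mu$, and $|(G,k)|\leq\|\rho G\|\|k\|_\rho$, we obtain
\begin{equation}\label{energy}
\frac d{dt}\|k\|^2+2(|\beta|+1)\|k\|^2+c\|k\|_\rho^2\leq C\|\rho G\|^2.
\end{equation}
Since $\delta(t')\leq\delta(t)e^{|\beta||t-t'|}$, integration gives
\begin{equation}\label{k_bound}
\|k(t)\|\leq CA\delta(t),\qquad\int_J\|k\|_\rho^2\,dt\leq CA^2\delta_J^2,
\end{equation}
with $C$ independent of $t_0$. If $\kappa=-1$ we take $t_0=T$. If $\kappa=1$ we let $t_0\to-\infty$; the solutions converge by \eqref{energy} applied to their differences. In both cases we get a solution on $I$ which is linear in $G$ and satisfies \eqref{k_bound}. By \eqref{c_defn}, Lemma \ref{modes_lemma} and \eqref{k_bound},
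\begin{equation}\label{c_bound}
\int_J|c|\,dt\leq C\int_J\sum_\nu|(G,Y_\nu)|\,dt+CA\delta_J.
\end{equation}

\emph{Step 2: the modes.} Let $s=(s_\nu)$ be continuous on $I$ with $\|s\|_\delta:=\sup_I|s|/\delta<\infty$. Apply Step 1 to $G:=F+\sum_\nu s_\nu R_\nu$. If $s$ is $C^1$, then $h:=k+\sum_\nu s_\nu Y_\nu$ satisfies
\begin{equation*}
\partial_th-\cA h=F+\sum_\nu(\dot s-Bs+c)_\nu Y_\nu.
\end{equation*}
So we need $\dot s=Bs-c$. Let $o(1)$ denote a quantity which tends to zero with $\eps_0$. For body modes, $|(F,Y)|\leq C\|\rho F\|$. Part 3 of Lemma \ref{modes_lemma} and \eqref{c_bound} therefore give
\begin{equation}\label{coupling}
\sup_I\frac{\|\rho G\|}{\delta}+\sup_J\frac1{\delta_J}\int_J|c|\,dt\leq C\|F\|_\cY+o(1)\|s\|_\delta.
\end{equation}

The matrix $B-\beta$ has no imaginary eigenvalues. Hence $\frac d{dt}-(B-\beta)$ has a fundamental solution $\mathcal{G}$ on $\R$ which decays exponentially in both directions. Set
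\begin{equation*}
\tilde s(t):=-\delta(t)\int_I\mathcal{G}(t-t')\,\frac{c(t')}{\delta(t')}\,dt'.
\end{equation*}
Then $\frac d{dt}\tilde s=B\tilde s-c$, and $\|\tilde s\|_\delta\leq C\|F\|_\cY+o(1)\|s\|_\delta$ by \eqref{coupling}. The map $(F,s)\mapsto\tilde s$ is linear. So for small $\eps_0$ there is a unique $s$ with $\tilde s=s$. It is $C^1$, it is linear in $F$, and $\|s\|_\delta\leq C\|F\|_\cY$.

We define $\mathcal{S}F:=h$. By \eqref{k_bound} and \eqref{coupling}, $\|h\|\leq C\delta\|F\|_\cY$. Since $1-\Pi$ annihilates the bubble modes, the third term of $\|h\|_\cX$ is at most $C\|F\|_\cY$ by \eqref{k_bound}, \eqref{pi_bound} and part 1 of Lemma \ref{modes_lemma}.

\emph{Step 3: pointwise bounds.} Apply the local Schauder estimate, with an $L^2$-norm on the right hand side, to $\partial_th-\cA h=F$ on the rescaled cylinders. This gives
\begin{equation*}
|h|_{2,\alpha}\leq C\rho^{-n/2}\sup\|h\|+C\rho^2\sup|F|_{0,\alpha}\leq C\delta\rho^{-n/2}\|F\|_\cY,
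\end{equation*}
where the suprema are over a cylinder of twice the size. If $\kappa=-1$, cylinders meeting $t=T$ also involve the rescaled $C^{2,\alpha}$-norm of $h(T)=\sum_\nu s_\nu(T)Y_\nu$. It obeys the same bound, because every mode is $O_*(\rho^{-n/2})$.
\end{proof}

\subsection{The Nonlinear Terms}

\begin{proposition}\label{nonlinear}
If $\eps_0$ is small and $\|h\|_\cX,\|h'\|_\cX\leq1$, then
\begin{equation*}
\|Q(h)-Q(h')\|_\cY\leq C\eps_0^{1-\eta}\|h-h'\|_\cX.
\end{equation*}
\end{proposition}

\begin{proof}
Note that $\delta\rho^{-n/2}\leq\delta\eps^{-n/2}=\eps^{2-\eta}$, so $h$ and $h'$ are small. Write $d:=\|h-h'\|_\cX$. From \eqref{q_structure} and $\Rm=O_*(\rho^{-2})$ we get
\begin{equation*}
|Q(h)-Q(h')|_{0,\alpha}\leq Cd\,\delta^2\rho^{-n-2},\qquad|Q_3(h)-Q_3(h')|\leq Cd\,\delta^3\rho^{-3n/2-2}.
\end{equation*}
Consequently
\begin{align*}
\rho^{n/2+2}|Q(h)-Q(h')|_{0,\alpha}&\leq Cd\,\delta\eps^{2-\eta},\\
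\|\rho(Q(h)-Q(h'))\|&\leq Cd\,\delta^2\eps^{-n/2-1}=Cd\,\delta\eps^{1-\eta},\\
|(Q_3(h)-Q_3(h'),Z)|&\leq Cd\,\delta^3\eps^{-n-2}=Cd\,\delta\eps^{2-2\eta}.
\end{align*}
Since $Q_2(h,h)-Q_2(h',h')=Q_2(h+h',h-h')$, it remains to prove that
\begin{equation}\label{bilinear}
\int_J|(Q_2(h_1,h_2),Z)|\,dt\leq C\eps_0^{1-\eta}\delta_J\|h_1\|_\cX\|h_2\|_\cX.
\end{equation}

Assume that $h_1$ and $h_2$ have norm one, and write $h_i=z_i+w_i$ with $z_i:=\Pi h_i$. Each $z_i$ is a combination of bubble modes with coefficients at most $C\delta$. We treat the three terms of
\begin{equation*}
Q_2(h_1,h_2)=Q_2(z_1,z_2)+Q_2(z_1,w_2)+Q_2(h_2,w_1).
\end{equation*}

Set $|k|_1:=|k|+\rho|\nabla k|$. Integrating the second derivatives in $Q_2$ by parts once, and using $\rho\geq\eps$ and $\||Z|_1\|\leq C$, we find for any $k$ and $w$ that
\begin{equation*}
|(Q_2(k,w),Z)|\leq C\int_M\rho^{-2}|k|_1|w|_1|Z|_1\,dV\leq C\eps^{-1}\sup_M|k|_1\,\|w\|_\rho.
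\end{equation*}
For $k=z_1$ and $k=h_2$ we have $\sup_M|k|_1\leq C\eps^{2-\eta}$. Moreover $\int_J\|w_i\|_\rho\,dt\leq\delta_J$. So the last two terms satisfy \eqref{bilinear}.

For the first term, let $Z',Z'',Z$ be bubble modes coming from $o',o'',o$. We may assume that they belong to the same bubble, since otherwise their supports are disjoint. With $b_\eps$ as in \eqref{b_eps} and $\chi=\chi(2\eps r/r_0)$, scaling gives
\begin{equation*}
(Q_2(Z',Z''),Z)=\eps^{-n/2-2}\int_N\big\langle Q_2^{b_\eps}(\chi o',\chi o''),\chi o\big\rangle_{b_\eps}\,dV_{b_\eps}.
\end{equation*}
Replace $b_\eps$ by $b$ and $\chi$ by $1$. This changes the integrand by at most $C\eps^2r^2\cdot r^{-3\tau-2}$, by \eqref{b_eps} and because $\eps r\geq r_0/2$ wherever $\chi\neq1$. The resulting integral vanishes by Lemma \ref{cubic_lemma}. Hence $|(Q_2(Z',Z''),Z)|\leq C\eps^{-n/2}$, and so
\begin{equation*}
|(Q_2(z_1,z_2),Z)|\leq C\delta^2\eps^{-n/2}=C\delta\eps^{2-\eta}.
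\end{equation*}
This proves \eqref{bilinear}.
\end{proof}

\subsection{Construction of the Flows}

\begin{proof}[Proof of Theorem \ref{main_thm}]
We have $Q(0)=0$. By Lemma \ref{e_norm} and Propositions \ref{linear} and \ref{nonlinear}, for small $\eps_0$ the map $h\mapsto\mathcal{S}(E+Q(h))$ is a contraction of the closed unit ball of $\cX$. Its fixed point $h$ solves \eqref{h_eqn}.

On each rescaled cylinder, \eqref{h_eqn} is a quasilinear parabolic system with uniformly smooth coefficients, and $\rho^2E=O_*(\delta\rho^{-n/2})$. If $\kappa=-1$, replace $T$ by $T+1$. Interior regularity then shows that $h$ is smooth, with
\begin{equation}\label{final}
\rho^i|\nabla^ih|\leq C_i\,\delta\rho^{-n/2}\leq C_i\,\eps^{2-\eta}\qquad\text{for all }i\geq0.
\end{equation}
As $M$ is closed, $-W$ generates diffeomorphisms $\varphi_t$ for all $t\in I$. The metrics $g(t):=\varphi_t^*(\bar g+h)$ solve \eqref{nrf}.

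The three properties are invariant under diffeomorphisms, so by \eqref{final} it is enough to check them for $\bar g$. The first follows from part 2 of Lemma \ref{error_lemma}, since each component of $\{\rho\leq s\}$ has diameter at most $Cs$. The second follows from \eqref{b_eps}. The upper curvature bound is contained in Lemma \ref{error_lemma}. The lower bound follows from the second property, since $N_j$ is not flat when $\Gamma_j$ is non-trivial. Finally, $\bar g$ is uniformly equivalent to $\eps^2b_j$ on $\{\rho\leq2r_0\}$ and to $g_o$ on $\{\rho\geq r_0\}$, which gives the volume bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cy_cor}]
Calabi--Yau ALE manifolds are linearly stable and integrable, by Deruelle--Kr\"oncke \cite{dk}. Integrability means that the nearby gauged Ricci-flat metrics form a smooth manifold, in a weighted space of decaying tensors, with tangent space $\cK$. So each $o\in\cK$ is the velocity at $s=0$ of a smooth curve $b_s$ of Ricci-flat metrics whose acceleration $k$ decays at infinity. Differentiating $\Ric(b_s)=0$ twice and using the linear part of \eqref{deturck} gives
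\begin{equation*}
\frac{d^2}{ds^2}\Big|_{s=0}\Ric(b+so)=\frac12\big(L_bk-\mathcal{L}_{W_1(k)}b\big).
\end{equation*}
By Lemma \ref{kernel_lemma} and integration by parts, the right hand side is orthogonal to $\cK$. Thus \eqref{unobstructed} holds and Theorem \ref{main_thm} applies. Calabi's metric is a Calabi--Yau ALE metric asymptotic to $\mathbb{C}^m/\mathbb{Z}_m$, with $\mathbb{Z}_m$ acting by scalars, and $S^{2m}/\mathbb{Z}_m$ has two singular points of this type.

It remains to give hyperbolic examples, for which we use the standard arithmetic construction. Let $m$ be an odd prime, $\zeta:=e^{2\pi i/m}$ and $\theta:=\zeta+\zeta^{-1}$. Let $K\subset\R$ be a totally real number field with $\theta\in K\neq\mathbb{Q}$, and let $\mathcal{O}$ be its ring of integers. Choose $\xi\in\mathcal{O}$ which is positive, and negative under all other embeddings of $K$. The form
\begin{equation*}
q:=\sum_{i=1}^m\big(x_i^2+\theta x_iy_i+y_i^2\big)-\xi z^2
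\end{equation*}
has signature $(2m,1)$, and its other conjugates are definite. So the group $G_0$ of elements of $\mathrm{O}(q,\mathcal{O})$ preserving a sheet of $\{q=-1\}$ is a cocompact lattice acting on $\mathbb{H}^{2m}$ \cite{bhc}. It contains the element $\vartheta$ of order $m$ which multiplies each $x_i+y_i\zeta$ by $\zeta$ and fixes $z$.

The elements of finite order in $G_0$ have only finitely many characteristic polynomials. Choose a prime ideal $\mathfrak{p}$ modulo which these stay distinct, and let $G\subset G_0$ be the finite index subgroup of elements congruent to a power of $\vartheta$. An element of finite order which is congruent to $\vartheta^i$ has the same characteristic polynomial as $\vartheta^i$. In particular it is trivial if $m$ divides $i$. So each non-trivial point stabilizer in $G$ has order $m$ and is generated by an element with the eigenvalues of $\vartheta$. On the tangent space, such an element is conjugate in $\mathrm{O}(2m)$ to multiplication by $\zeta$. Hence all singularities of $\mathbb{H}^{2m}/G$ are of type $\mathbb{C}^m/\mathbb{Z}_m$, and the fixed point of $\vartheta$ gives at least one.
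\end{proof}

\begin{remark}
Condition \eqref{unobstructed} is used only for the term $Q_2(z_1,z_2)$ in Proposition \ref{nonlinear}. A kernel element of relative size $\eps^2$ interacts with itself at order $\eps^{-2}(\eps^2)^2=\eps^2$, which is the size of the error $E$ on the bubble. Without \eqref{unobstructed}, one therefore expects the linear equation for the bubble modes to be replaced by a quadratic one containing no small parameter. We do not know whether that equation always has a bounded solution. This is what separates Theorem \ref{main_thm} from conjecture (B) for arbitrary linearly stable bubbles.
\end{remark}

\end{document}
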